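# Uniform exactness of linear groups over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Cayley graph of a $k$-generated subgroup of $\mathrm{GL}_d(K)$, for any field $K$, can be cut at random, each edge with probability at most $\varepsilon$, into pieces lying within distance $R$ of cosets of finite subgroups. The radius $R$ depends only on $d$, $k$ and $\varepsilon$. This settles the linear case of a conjecture of Ozawa in every characteristic: a linear group is uniformly exact if and only if its finite subgroups have triangularisable subgroups of bounded index. We also obtain pseudospectral enclosures for band operators on linear groups, with an error that is independent of the field and of the generators.

## 1 Introduction and overview

On a group with property A, norms and spectra of band operators can be recovered from finite patches. Linear groups have this property [11], but the size of the patches depends on the group and its generators. We determine when this dependence can be removed, and what takes the place of bounded patches when it cannot.

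**Uniform exactness.** For a finite symmetric subset $S$ of a group, let $B_R$ be the word ball in $\langle S\rangle$. We call a class of groups *uniformly exact* if for all $k$ and $\varepsilon>0$ there is an $R$ with the following property. For every symmetric set $S$ of at most $k$ elements in one of the groups, there are probability measures
$$\xi_x\in\operatorname{Prob}(xB_R)\quad\text{with}\quad\|\xi_x-\xi_{xs}\|_1\le\varepsilon\qquad(x\in\langle S\rangle,\ s\in S).\tag{1.1}$$
This is the finitary form of a notion due to Ozawa [15], who conjectured that linear groups are uniformly exact. Some hypothesis is needed in positive characteristic. An amenable uniformly exact group is uniformly amenable [15], and $\mathrm{SL}_2(\overline{\mathbb F}_p)$ is not.

**Windows.** We show that finite subgroups are the only obstruction. A *window of radius $R$* is a set $HB_R$, where $H$ is a finite group generated by a subset of $B_R$. A set is *$R$-small* if it lies in a left translate of such a window.

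**Theorem 1.1.** *For all $d,k\in\mathbb N$ and $\varepsilon>0$ there is an $R$ such that the following holds. For every field $K$ and every symmetric $S\subset\mathrm{GL}_d(K)$ with $|S|\le k$, there is a random partition of $\langle S\rangle$ into $R$-small sets which separates each pair $x,xs$ $(s\in S)$ with probability at most $\varepsilon$.*

**Corollary 1.2 (Characterisation of uniform exactness).** *For a class of subgroups of $\mathrm{GL}_d(K)$, where $d$ is fixed and $K$ may vary, the following are equivalent.*

*a) The class is uniformly exact.*

*b) There is a $J$ such that every finite subgroup of a group in the class has a subgroup of index at most $J$ that is triangularisable over $\overline K$.*

**The argument.** A failure of Theorem 1.1 gives a sequence of locally expanding graphs, labelled by matrices over one function field. We study the pole divisors of the products of labels along paths. Truncating at many random places makes the heights of these products grow sublinearly, and this forces the self-intersection of the divisors to be of less than maximal order. Such a degeneracy then allows us to lower the transcendence degree of the field of eigenvalues, which contradicts a minimal choice.

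**Related work.** The closest work is [15]. It proves uniform exactness for free groups, limit groups and further classes, among them torsion-free hyperbolic groups with tame geometry at infinity. Heights were brought to uniformity questions for linear groups by Breuillard [4, 5]; see [2] for uniform spectral gaps. We do not use the height gap theorem.

Our truncation uses the sliding sine weight of Chandler-Wilde, Lindner and Seifert [6], whose gain over a sharp cut-off is essential in Lemma 4.5. That step is akin to the compression criterion of Guentner and Kaminker [12]. The minimax and removal arguments of Section 3 are as in Elek [10]. For the passage from partitions to operator norms see [7]. Further borrowed ideas are credited where they occur.

**Structure of the paper.** Sections 2 and 3 collect the algebraic and the combinatorial tools. Section 4 contains the proofs and the spectral consequences. Examples and possible extensions follow in Sections 5 and 6.

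## 2 Notations and tools

**Norms.** For a non-archimedean absolute value $v$ with valuation ring $O_v$, let $\|g\|_v$ be the largest modulus of an entry of $g$. In the archimedean case we use the Euclidean operator norm. Every invertible matrix has an Iwasawa decomposition $bu$, with $b$ upper triangular and $u$ in $\mathrm{GL}_d(O_v)$, respectively unitary.

**Heights.** See [3, Ch. 1]. A number field carries its usual absolute values, with weights $n_v$ whose archimedean part sums to $1$. A finitely generated field that is transcendental over its prime field carries *geometric* absolute values, given by the prime divisors of a normal projective model and weighted by degree. An element is integral at all geometric absolute values exactly when it is algebraic over the prime field. In both cases the product formula holds. For a finite set $W$ of scalars we put
$$h(W)=\sum_v n_v\log\max\big(1,\max_{f\in W}|f|_v\big).$$
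Here and below, a set of matrices stands for the set of its entries.

**Divisors.** Let $K/K_0$ be finitely generated of transcendence degree $N\ge1$. We use $\mathbb Q$-Cartier divisors on normal projective models of $K/K_0$, identified under pull-back. For finite $W\subset K$, let $D(W)$ be the common pole divisor of $W\cup\{1\}$, on a model where $(1:W)$ is a morphism. It is nef, and $D(WW')\le D(W)+D(W')$. We need four standard facts.

* (D1) Intersection numbers of nef divisors are monotone in each argument.
* (D2) If $K$ is finite over $K_0(W)$, then $D(W)^N>0$, and the $m$-fold products from $W\cup\{1\}$ span a $K_0$-space of dimension asymptotic to $D(W)^Nm^N/(N!\,[K:K_0(W)])$.
* (D3) For $\zeta\in K$ transcendental over $K_0$, the number $D(W)^{N-1}\cdot D(\zeta)$ is the top self-intersection of $D(W)$ over $K_0(\zeta)$. For $N=1$ it is $[K:K_0(\zeta)]$.
* (D4) *Siu's inequality* ([14, Thm. 2.2.15]; see [8] for arbitrary fields). If $P,P'$ are nef and $P^N>N\,P^{N-1}\cdot P'$, then $P-P'$ is $\mathbb Q$-linearly equivalent to an effective divisor.

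**Linear groups.** By [11], (1.1) holds for each fixed $S\subset\mathrm{GL}_d(K)$ with $R=R(S,\varepsilon)$. For the following facts see [16]. An absolutely irreducible matrix group whose traces lie in an algebraically closed subfield is conjugate to a group defined over that subfield. A linear group satisfying a non-trivial law has a triangularisable subgroup of finite index (Platonov, Mal'cev).

## 3 Weighted graphs and their patches

Our graphs $F$ are finite and non-empty, with vertex weights $w(x)>0$ and edge weights $c(xy)\ge0$ such that $\sum_yc(xy)\le w(x)$. For $\psi\ge0$ put
$$\|\psi\|=\sum_xw(x)\psi(x),\qquad\|\nabla\psi\|=\sum_{\text{edges }xy}c(xy)|\psi(x)-\psi(y)|.$$
Suppose that a family of *small* vertex sets, closed under subsets, is given. We call $F$ *$\varepsilon$-expanding* if $\|\nabla1_U\|\ge\varepsilon\|1_U\|$ for all small $U$. By integration over level sets, the inequality extends to all $\psi\ge0$ with small support.

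A *cover* is a possibly infinite graph $F\times Y$ in which the edges over each edge of $F$ form a bijection of $Y$. Weights are lifted, and a finite set is small if its projection is.

**Lemma 3.1 (Patches still expand).** *Let $F$ be $\varepsilon$-expanding. Let $\psi\ge0$ be a non-zero, finitely supported function on a cover, with $\|\nabla\psi\|\le\frac\varepsilon4\|\psi\|$. Then $\operatorname{supp}\psi$ contains a connected $\frac\varepsilon4$-expanding subgraph.*

**Proof.** Summing over fibres shows that small subsets of the cover satisfy the expansion inequality. Some non-empty level set $V$ of $\psi$ has $\|\nabla1_V\|\le\frac\varepsilon4w(V)$. Successively remove from $V$ small sets $U_i$ that violate $\frac\varepsilon4$-expansion in the remaining graph. If this exhausted $V$, we would get
$$\varepsilon w(V)\le\sum_i\|\nabla1_{U_i}\|\le\Big(\frac\varepsilon4+2\cdot\frac\varepsilon4\Big)w(V).$$
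So something remains, and we take a component of it. ∎

**Lemma 3.2 (Soft truncation).** *Let $a_1,\dots,a_m:F\to\mathbb R$ change by at most $1$ along edges, and let $\Theta_1,\dots,\Theta_m>0$. There is a non-zero $\psi\ge0$ on $F$ with*
$$\|\nabla\psi\|\le\pi\Big(\sum_j\Theta_j^{-2}\Big)^{1/2}\|\psi\|$$
*such that each $a_j$ oscillates by at most $\Theta_j$ on $\operatorname{supp}\psi$.*

**Proof.** Let $\omega_j(r)=\sqrt{2/\Theta_j}\cos(\pi r/\Theta_j)$ for $|r|\le\Theta_j/2$, and zero otherwise. Then $\|\omega_j\|_2=1$ and $\|\omega_j'\|_2=\pi/\Theta_j$. Put $\Omega_x(z)=\prod_j\omega_j(a_j(x)-z_j)$ for $z\in\mathbb R^m$.

Since $1-\prod r_j\le\sum(1-r_j)$ for $r_j\in[0,1]$, neighbours satisfy $\|\Omega_x-\Omega_y\|_2^2\le\pi^2\sum\Theta_j^{-2}$. Also $\|\Omega_x^2-\Omega_y^2\|_1\le2\|\Omega_x-\Omega_y\|_2$, and the total edge weight is at most $w(F)/2$. So $\psi_z(x)=\Omega_x(z)^2$ satisfies the inequality after integration in $z$, and hence for some $z$ with $\psi_z\ne0$. ∎

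**Lemma 3.3.** *If the conclusion of Theorem 1.1 fails for given $S,R,\varepsilon$, then some finite subgraph of the Cayley graph, suitably weighted, is connected and $\frac\varepsilon2$-expanding for the $R$-small sets.*

**Proof.** Each point lies in finitely many $R$-small sets. By compactness, the conclusion therefore fails on a finite subgraph. The minimax theorem gives a probability $c$ on its edges such that every partition into small sets cuts weight more than $\varepsilon$. Put $w(x)=\sum_yc(xy)$ and discard vertices of weight zero. The total vertex weight is $2$. Successive removal of small sets that violate $\frac\varepsilon2$-expansion cannot exhaust the graph, as it would cut weight less than $\varepsilon$. ∎

## 4 Main results and proofs

Until the end of Section 4.4 we assume that Theorem 1.1 fails for some $d,k,\varepsilon$. We pass to subsequences freely.

### 4.1 A minimal counterexample

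For each $R=n$ take a counterexample $\Gamma_n=\langle S_n\rangle$ over an algebraically closed field $K_n$. We may assume that the characteristics are all zero or all positive. We may also assume that the $S_n$ are tuples of the same length, and that each integer polynomial in their entries vanishes either for all large $n$ or for no large $n$.

The polynomials of the first kind form a finitely generated prime ideal. This gives a generic tuple $S$ over a domain, a group $\Gamma=\langle S\rangle$, and, for large $n$, ring homomorphisms $\varphi_n$ with $\varphi_n(S)=S_n$. Let $\mathbb K$ be the algebraic closure of the fraction field, and extend $\varphi_n$ to a place $\mathbb K\to K_n\cup\{\infty\}$. By integral dependence, each $f\in\mathbb K^\times$ has $\varphi_n(f)\ne0,\infty$ for large $n$.

**Systems.** A *system* consists of connected weighted graphs $F_n$, for infinitely many $n$, with the following data.

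* The edges carry labels $t_{xy}=t_{yx}^{-1}$ from a fixed finite subset of $\Gamma$.
* There are maps $p:F_n\to\Gamma_n$ with $p(y)=p(x)\varphi_n(t_{xy})$.
* For some $\varepsilon>0$ and some $R_n\to\infty$, each $F_n$ is $\varepsilon$-expanding, where $U$ counts as small if $p(U)$ is $R_n$-small.

Systems exist by Lemma 3.3. We always arrange that, for each $\ell$, the products of labels along paths of length at most $\ell$ in $F_n$ form a set $\mathcal W_\ell$ independent of large $n$. These sets are symmetric, contain $1$, and satisfy $\mathcal W_{\ell+m}\subset\mathcal W_\ell\mathcal W_m$. The *group* of the system is $\Lambda=\langle\mathcal W_1\rangle$. After a left translation, $p(F_n)\subset\varphi_n(\Lambda)$.

A second system is a *refinement* of the first if $\mathcal W'_\ell\subset Z^{-1}\mathcal W_\ell Z$ for some finite $Z\subset\Lambda$ and all $\ell$. This relation is transitive and implies $\Lambda'\le\Lambda$. If $\mathcal W_\ell'\subset\mathcal W_\ell$ and the indices $n$ form a subsequence, we speak of a *restriction*. Applying Lemma 3.1 to each $F_n$ gives a restriction.

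**Lemma 4.1 (Reduction to a stabiliser).** *Let $\Lambda$ act on a set $Y$. Suppose that for every $\eta>0$ there are a finite $Y_0\subset Y$ and, for large $n$, measures $m_x\in\operatorname{Prob}(Y_0)$, $x\in F_n$, with*
$$\sum_{xy} c(xy)\|m_x-t_{xy}m_y\|_1\le\eta\,w(F_n).$$
*Then the group of some refinement fixes a point of $Y$.*

**Proof.** Join $(x,t_{xy}q)$ to $(y,q)$ in $F_n\times Y$, and apply Lemma 3.1 to $\psi(x,q)=m_x(q)$. The second coordinates in the resulting connected graph lie in one orbit $\Lambda q_0$, which we may take independent of $n$. For $q\in Y_0\cap\Lambda q_0$ choose $b_q\in\Lambda$ with $b_qq_0=q$.

Give the edge from $(x,q)$ to $(y,q')$ the label $b_q^{-1}t_{xy}b_{q'}$, which fixes $q_0$, and put $p'(x,q)=p(x)\varphi_n(b_q)$. Expansion persists after $R_n$ is lowered by the largest word length of a $b_q$. ∎

**The minimal choice.** Fix a system for which the eigenvalues of the elements of $\Lambda$ generate a field of least possible transcendence degree $N_0$ over the prime field. Put $T=\mathcal W_1$.

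Conjugate $\Lambda$ over $\mathbb K$ to block triangular form with irreducible diagonal blocks, and let $\rho(g)$ be the block diagonal part of $g$. By Section 2 we can arrange that the field $K$ generated by the entries of $\rho(T)$ has transcendence degree $N_0$. Minimality gives:

$(\ast)$ *For every refinement, $K$ is algebraic over the field generated by the coefficients of the characteristic polynomials of the elements of $\Lambda'$.*

Let $E_n\subset K_n$ be the field generated by the entries of $\varphi_n\rho(T)$. Taking block diagonal parts of $p$, in any refinement, gives maps
$$\bar p:F_n\to\mathrm{GL}_d(E_n),\qquad\bar p(y)=\bar p(x)\,\varphi_n\rho(t_{xy}).$$
The next lemma is the only place where the finite groups in our windows are needed.

**Lemma 4.2.** *For large $n$ the field $E_n$ is infinite, and $N_0\ge1$.*

**Proof.** Suppose $E_n$ is finite. Then $\varphi_n(\Lambda)$ has a unipotent subgroup of finite index. This subgroup is finitely generated, nilpotent and torsion, so $\varphi_n(\Lambda)$ is finite. It is generated by words of bounded length. For large $n$, the whole of $F_n$ is then small, which contradicts expansion.

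If $N_0=0$, it follows that the $K_n$ have characteristic zero and $K$ is a number field. Then $\varphi_n$ is injective on $K$, so the kernel of $\varphi_n|_\Lambda$ is unipotent and hence amenable. Take $\xi$ as in (1.1) for the fixed group $\Lambda=\langle T\rangle$, with error $\eta$. Let $m_x$ be the average of $g^{-1}\xi_g$ over the coset $\{g\in\Lambda:\varphi_n(g)=p(x)\}$, with respect to a right-invariant mean on the kernel.

These measures lie on a fixed finite set, and $\|m_x-t_{xy}m_y\|_1\le\eta$. Lemma 4.1 with $Y=\Lambda$ gives a system with trivial labels. Its maps $p$ are constant, which again contradicts expansion. ∎

**Convention.** From now on all systems are refinements of the minimal one, and we write $g$ for $\rho(g)$.

Let $K_0\subset K$ be a subfield with $N=\operatorname{trdeg}(K/K_0)\ge1$, and put $D_\ell=D(\mathcal W_\ell)$. As $D_\ell\le\lceil\ell/j\rceil D_j$, the numbers $D_\ell^N/\ell^N$ converge to their infimum. We call the system *degenerate over $K_0$* if this limit is zero. Theorem 1.1 follows from the next two statements, which contradict each other.

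**Proposition 4.3.** *Some refinement is degenerate over the prime field.*

**Proposition 4.4.** *No refinement is degenerate over any $K_0$.*

### 4.2 Heights: proof of Proposition 4.3

Here $N=N_0$. By Lemma 4.2 we may assume that either all $E_n$ carry geometric absolute values or all are number fields. Put $\lambda_v=\max_{t\in T}\log\|\varphi_nt\|_v$, increased by $1$ if $v$ is archimedean, and let $h_n=\sum_vn_v\lambda_v>0$.

#### 4.2.1 Truncation at random places

**Lemma 4.5.** *After a restriction, there is a $C$ such that*
$$\limsup_{n}\ h(\varphi_ng)/h_n\le C\ell^{7/8}\qquad(\ell\ge1,\ g\in\mathcal W_\ell).\tag{4.1}$$

**Proof.** Fix $n$ and a place $v$ with $\lambda_v>0$, and put $f_g(v)=\lambda_v^{-1}\log^+\|\varphi_ng\|_v$. Take Iwasawa decompositions $\bar p(x)=b(x)u(x)$. Along an edge, the triangular matrix
$$b(x)^{-1}b(y)=u(x)\varphi_n(t_{xy})u(y)^{-1}$$
and its inverse have norm at most $e^{\lambda_v}$. So the $d$ functions $\lambda_v^{-1}\log|b(x)_{jj}|_v$ change by at most $1$.

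Suppose they oscillate by at most $\Theta$ on a path of length at most $\ell$ with product $g$. An entry of the product of the triangular matrices is a sum of at most $\ell^{d-1}$ terms. Each term has fewer than $d$ off-diagonal factors and at most $d$ runs of diagonal factors, and each run telescopes. Hence
$$f_g(v)\le d(\Theta+2+\log\ell).\tag{4.2}$$

Put $\Theta_i=\Theta_1i^{2/3}$, with $\Theta_1$ so large that $\pi(d\sum_i\Theta_i^{-2})^{1/2}\le\varepsilon/4$. Put $m_\ell=\lceil\ell^{5/4}\rceil$, and for $g\in T^\ell$ let
$$\mathcal B_{g,\ell}=\{v:f_g(v)>d(\Theta_{m_\ell}+2+\log\ell)\}.$$
Draw places $v_1,v_2,\dots$ independently with law $\mu_n(v)=n_v\lambda_v/h_n$. Choose $\ell_0$ with $\sum_{\ell\ge\ell_0}|T|^\ell e^{-\ell^{9/8}}<1$. With positive probability, every $\mathcal B_{g,\ell}$ with $\ell\ge\ell_0$ and measure greater than $\ell^{-1/8}$ contains one of $v_1,\dots,v_{m_\ell}$. Fix such a sample.

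Apply Lemmas 3.2 and 3.1 to the $d$ functions at each $v_i$, $i\le m_n$, with length $\Theta_i$. Let $\ell_0\le\ell\le n$, and let $g$ be the product along a path of length at most $\ell$ in the resulting graph. By (4.2), $\mathcal B_{g,\ell}$ misses $v_1,\dots,v_{m_\ell}$, so its measure is at most $\ell^{-1/8}$. Since $f_g\le\ell$,
$$h(\varphi_ng)/h_n\le\int f_g\,d\mu_n\le C\ell^{5/6}+\ell^{7/8}.\qquad∎$$

A sharp cut-off would require $\sum\Theta_i^{-1}<\infty$, and this argument would then give no sublinear bound.

#### 4.2.2 Geometric or unbounded heights

Assume that the absolute values are geometric or that $h_n\to\infty$. The use of Siu's inequality for small heights is familiar from Yuan [17].

For finite $W\subset K$ we have $h(\varphi_nW)=O(h_n)$. So we may assume that all limits
$$\alpha(D(W))=\lim_nh(\varphi_nW)/h_n$$
exist. They define a linear functional on the $\mathbb Q$-span of the $D(W)$, non-negative on divisors that are $\mathbb Q$-linearly equivalent to effective ones.

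Indeed, for sets of scalars containing $1$, both $D$ and $h$ are additive under products. If $D(W)\le D(W')+\operatorname{div}f$, then each element of $fW$ satisfies a monic equation whose $i$th coefficient is a form of degree $i$ in $W'$ over the prime field. The product formula gives $h(\varphi_nW)\le h(\varphi_nW')+O(1)$, with no error term in the geometric case.

Put $H=D(T)$, so that $\alpha(H)=1$ and $D_\ell\le\ell H$. We upgrade (4.1) to the joint estimate
$$\alpha(D_\ell)=o(\ell).\tag{4.3}$$
Fix a rational $\delta\in(0,1)$. Among the divisors $P=D(W)/m$ with $\delta H\le P\le H$ and $\alpha(P)<2\delta$, choose one for which $P^N$ is at least half the supremum. Fix a normal model $Y$ carrying $P$ and $H$, and let $E^1,\dots,E^r$ be the components of $H$ on $Y$.

Given $\ell$, choose $g_i\in\mathcal W_\ell$ with the highest pole along $E^i$, and set
$$P'=\max\big(P,\ D(g_1)/\ell,\dots,D(g_r)/\ell\big).$$
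This is again of the form $D(W)/m$, and $\alpha(P')\le\alpha(P)+Cr\ell^{-1/8}<2\delta$ for large $\ell$. Thus $P^{N-1}\cdot P'\le P'^N\le2P^N$.

By (D4), some $Z=3NP+\frac1m\operatorname{div}f$ satisfies $Z\ge P'$. The divisor $\ell Z$ is $\mathbb Q$-Cartier on $Y$ and bounds the poles of $\mathcal W_\ell$ along every prime divisor of $Y$. It therefore does so on every higher model. Hence $D_\ell\le\ell Z$ and $\alpha(D_\ell)\le6N\delta\ell$, which proves (4.3).

Suppose $D_\ell^N\ge c\ell^N$ for all $\ell$, with $c>0$. As $D_\ell^{N-1}\cdot H\le\ell^{N-1}H^N$, (D4) applies to $D_\ell-c'\ell H$ for a fixed rational $c'>0$. This gives $\alpha(D_\ell)\ge c'\ell$, contrary to (4.3). So the system is degenerate.

#### 4.2.3 Number fields with bounded heights

In the remaining case, let $A$ be the $\mathbb Q$-algebra generated by the entries of $T$, and put $X=\operatorname{Spec}A$. Consider the uniform measures on the points $\sigma\varphi_n\in X(\mathbb C)$, where $\sigma:E_n\to\mathbb C$ runs through the embeddings. They are tight because $h_n$ is bounded. Let $\mu$ be a weak limit.

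If $0\ne f\in A$ and $|f|\le e^{-\tau}$ on an open set $U$, with $\tau>0$, then the product formula gives
$$\tau\,\mu(U)\le\limsup_nh(\varphi_nf)<\infty.\tag{4.4}$$
In particular $\mu\{f=0\}=0$.

Choose a Noether normalisation $\mathbb Q[x_1,\dots,x_N]\subset A$. The $x_i$ are local coordinates at $\mu$-almost every point. By differentiation of measures we can pick such a point $z_0$ whose open polydiscs satisfy $\mu(\Delta_r)\ge c_0r^{2N}$ for small $r$, with $c_0>0$.

**Lemma 4.6 (Bounded jets).** *For each $s\ge1$ there is a restriction for which the Taylor polynomials of degree $<s$ at $z_0$ of all $g\in\bigcup_\ell\mathcal W_\ell$ form a bounded set.*

**Proof.** Write $j(g)\in\mathrm{GL}_d(\mathbb C[z]/(z)^s)$ for the Taylor polynomial. Let $P$ be the solvable Lie group of jets with upper triangular constant term.

Choose $\sigma_n$ with $\sigma_n\varphi_n\to z_0$, and decompose $\sigma_n\bar p(x)=b(x)u(x)$. Then $u(x)j(t_{xy})u(y)^{-1}$ is within $o(1)$ of some $\gamma_{xy}=\gamma_{yx}^{-1}\in P$, uniformly over the edges as $n\to\infty$. The $\gamma_{xy}$ lie in a fixed compact set.

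Reiter's condition gives a compactly supported probability density $f$ on $P$, for left Haar measure, that is $\eta$-invariant in $L^1$ under this compact set. The group $P$ is also amenable as a discrete group. So for each $n$ there is a finite non-empty $\Phi\subset P$ with $|\Phi\gamma_{xy}\triangle\Phi|\le\eta|\Phi|$ for all edges.

Join $(x,q)$ to $(y,q\gamma_{xy})$ in $F_n\times P$, and put $\psi_a(x,q)=1_\Phi(q)f(q^{-1}a)$. Integration over $a\in P$ shows that some $\psi_a\ne0$ has $\|\nabla\psi_a\|\le\eta\|\psi_a\|$. Apply Lemma 3.1 with $\eta=\varepsilon/4$. Along any path in $\operatorname{supp}\psi_a$, the product of the $\gamma_{xy}$ lies in the compact set $\operatorname{supp}f\,(\operatorname{supp}f)^{-1}$. Now let $n\to\infty$ with the path length fixed. ∎

**Slow growth near $z_0$.** Put $Q=2^{2N(N+1)+1}$. Lemma 4.6 with $s=1$ gives a $c$ such that $\|g(z_0)\|\le e^c-2$ for all path products $g$. Choose $s$ with $e^{Qc}2^{1-s}\le1$ and restrict again. For small $r_0$, all Taylor polynomials of degree $<s$ then have norm at most $e^c-1$ on $\Delta_{r_0}$, and all labels have norm at most $e^c$ there.

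Suppose $\mathcal W_\ell$ is bounded by $e^c$ on $\Delta_r$, where $r\le r_0$. Then $\mathcal W_{Q\ell}$ is bounded by $e^{Qc}$ on $\Delta_r$. By Cauchy's estimates its Taylor remainders are at most $1$ on $\Delta_{r/2}$, so it is bounded by $e^c$ on $\Delta_{r/2}$.

Fix $j$, and put $r=2^{-j}r_0$ and $\theta=2cQ^{-j}$. By induction and (4.1), for large $\ell$ every entry $f$ of $\mathcal W_\ell$ satisfies
$$\sup_{\Delta_r}\log|f|\le\theta\ell,\qquad\limsup_nh(\varphi_nf)\le\theta\ell.$$

**An auxiliary polynomial.** We argue as in the classical algebraicity criteria; see [1]. Let $q\in\mathbb N$ and $M=\lceil q\theta\ell\rceil$, with $\ell$ so large that $M\ge q$. Consider $\Psi\in\mathbb Z[x,y]$ of degree $<M$ in each $x_i$ and $<q$ in $y$, with coefficients of modulus at most $e^M$. Both $\sup_{\Delta_r}\log|\Psi(x,f)|$ and $\limsup_n h(\varphi_n\Psi(x,f))$ are at most $C_1M$, where $C_1\ge1$ is independent of $j,q,\ell,f$.

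Put $b=2C_1/\mu(\Delta_{r/2})$. Truncate Taylor series at degree $O(bM)$ and round the coefficients. This splits the holomorphic functions bounded by $e^{C_1M}$ on $\Delta_r$ into at most $\exp(C_2(bM)^{N+1})$ classes of diameter at most $e^{-bM}$ on $\Delta_{r/2}$, where $C_2=C_2(N)$.

There are at least $\exp(qM^{N+1})$ polynomials $\Psi$ with coefficients in $[0,e^M]$. For $q=\lfloor C_2b^{N+1}\rfloor+1$, two of them fall into the same class. Their difference $\Psi\ne0$ has $\Psi(x,f)=0$, by (4.4).

The minimal polynomial of $f$ is monic over $\mathbb Q[x]$ and divides $\Psi$, so its coefficients have degree at most $NM$. Hence $D_\ell\le NM\,D(x_1,\dots,x_N)$. Since $q\theta=O(2^{-j})$ and $j$ is arbitrary, the system is degenerate. This proves Proposition 4.3. ∎

### 4.3 Making the labels integral

For a non-archimedean absolute value $v$ on $K$, put
$$L_\ell(v)=\frac1\ell\max_{g\in\mathcal W_\ell}\log\|g\|_v,\qquad L(v)=\lim_\ell L_\ell(v)=\inf_\ell L_\ell(v).$$
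The condition $L(v)=0$ survives refinement and conjugation in $\mathrm{GL}_d(K)$.

**Proposition 4.7.** *Let $v_1,v_2,\dots$ be absolute values on $K$, not necessarily distinct, that are trivial on the prime field and satisfy $L(v_i)=0$. Then there are a refinement and a $C\in\mathrm{GL}_d(K)$ such that $C^{-1}\Lambda'C\subset\mathrm{GL}_d(O_{v_i})$ for infinitely many $i$.*

We need two lemmas. The first is close to the folding argument for the Nagata dimension of buildings in [13].

**Lemma 4.8 (A uniform bound).** *Suppose also that $\lambda_i=L_1(v_i)>0$. After a restriction and passage to a subsequence of $(v_i)$, there is an integer $M$ such that each $g\in\bigcup_\ell\mathcal W_\ell$ has $\log\|g\|_{v_i}\le M\lambda_i$ for large $i$.*

**Proof.** Fix $i$, rescale so that $\lambda_i=1$, and put $\delta=1/i$. Extend the valued field so that for each $r\in\mathbb R$ it has an element $\varpi^r$ of modulus $e^{-r}$. Let $O$ be its valuation ring.

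Choose $m$ with $L_m(v_i)\le\delta$. Then choose $n=n_i>n_{i-1}$ so large that all paths of length at most $m$ in $F_n$ have their products in $\mathcal W_m$. Define lattices
$$\mathcal M_x=\sum_\gamma\varpi^{\delta|\gamma|}g_\gamma O^d,$$
where $\gamma$ runs through the paths from $x$ of length $|\gamma|<m$, and $g_\gamma$ is the product along $\gamma$. Paths of length $m$ would contribute submodules of $O^d\subset\mathcal M_x$. Hence $\varpi^\delta t_{xy}\mathcal M_y\subset\mathcal M_x$.

By the elementary divisor theorem, $\mathcal M_x=u(x)\operatorname{diag}(\varpi^{a_j(x)})O^d$ with $u(x)\in\mathrm{GL}_d(O)$ and $a_1\le\dots\le a_d$. The inclusion, used in both directions, shows that the $a_j$ change by at most $2$ along edges. It also gives
$$\log\big|(u(x)^{-1}t_{xy}u(y))_{jj'}\big|\le\min\big(1,\ \delta+a_{j'}(y)-a_j(x)\big).\tag{4.5}$$

By Lemmas 3.2 and 3.1, pass to a subgraph on which each $a_j$ ranges in an interval of length $\Theta=\Theta(d,\varepsilon)$. Let $I$ be the $1$-neighbourhood of the union of these intervals, and let $\chi(r)$ be the length of $I\cap(-\infty,r]$. The right side of (4.5) is at most $\delta+\chi(a_{j'}(y))-\chi(a_j(x))$.

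By the ultrametric inequality these bounds telescope. So a path of length $\ell$ has $\log\|g\|\le\delta\ell+d(\Theta+2)$. The subgraphs of the $F_{n_i}$ form the required restriction. ∎

**Lemma 4.9 (From bounded to integral).** *Let $\kappa$ be a countable field with a non-trivial non-archimedean absolute value. Let $\Lambda$ act linearly on $\kappa^d$ so that $\bigcup_\ell\mathcal W_\ell$ is bounded. Then the group of some refinement stabilises a lattice, that is, a free submodule of rank $d$ over the valuation ring.*

**Proof.** *Invariant norms.* Let $\Omega$ be the compact space of sequences $\omega=(\omega_\ell)$ of sets with $1\in\omega_\ell\subset\mathcal W_\ell$. A vertex $x$ defines a point $\omega(x)$, which lists the elements of $\mathcal W_\ell$ arising from paths of length at most $\ell$ starting at $x$. Give $(\omega(x),t_{xy},\omega(y))$ the mass $c(xy)/w(F_n)$, and let $\vartheta$ be a weak limit of these measures. Put
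$$\mathcal N_\omega(z)=\sup\Big\{\|g^{-1}z\|:g\in\bigcup_\ell\omega_\ell\Big\},\qquad z\in\kappa^d.$$
Almost every triple $(\omega,t,\omega')$ satisfies $t\omega'_\ell\subset\omega_{\ell+1}$ and $t^{-1}\omega_\ell\subset\omega'_{\ell+1}$ for all $\ell$. It is therefore *good*, meaning that $\mathcal N_\omega(tz)=\mathcal N_{\omega'}(z)$ for all $z$. All choices below can be made Borel, because $\kappa$ is countable.

*Orthogonal bases.* Let $V_\omega$ be the span of a maximal $\mathcal N_\omega$-orthogonal family. For $\eta>0$, replace $\mathcal N_\omega$ by
$$\max\big(e^{-\eta}\mathcal N_\omega,\ \operatorname{dist}_{\mathcal N_\omega}(\cdot,V_\omega)\big).$$
The family stays orthogonal. If $V_\omega\ne\kappa^d$, it can now be extended by any $z\notin V_\omega$ for which the old norm satisfies $\mathcal N_\omega(z)\le e^\eta\operatorname{dist}(z,V_\omega)$.

A good triple stays good for all small $\eta$. To see this, put $\mathcal N=\mathcal N_\omega$, $V=V_\omega$ and $V'=tV_{\omega'}$. Maximality gives $\operatorname{dist}(z,V)<\mathcal N(z)$ for $z\ne0$. Testing on an orthogonal basis of $V'$, we get $\operatorname{dist}(\cdot,V)\le e^{-\eta}\mathcal N$ on $V'$ for small $\eta$. Hence
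$$\operatorname{dist}(\cdot,V)\le\max\big(\operatorname{dist}(\cdot,V'),\,e^{-\eta}\mathcal N\big)$$
everywhere, and likewise with $V$ and $V'$ exchanged.

After $d$ such steps every norm has an orthogonal basis $(e_j)$, and the triples that are not good have arbitrarily small measure.

*Rounding.* Let $G=\log|\kappa^\times|$. If $G$ is discrete, the unit ball of $\mathcal N_\omega$ is a lattice, and we let $m_\omega$ be the point mass there.

Otherwise, scale the basis so that weights $r_j=\log\mathcal N_\omega(e_j)$ that are congruent modulo $G$ are equal. Take a Borel map $f:\mathbb R\to G$ with $|f(r)-r|\le\eta$, and a Følner set $\Phi\subset G$. Replace each distinct weight $r$ by $f(r+q_r)-q_r$, where the $q_r$ are independent and uniform in $\Phi$. The new unit ball is a lattice. Let $m_\omega$ be its law.

A good triple provides two orthogonal bases $(e_j)$ and $(e_i')$ of one norm. If $e'_i=\sum_jg_{ij}e_j$, then $\log|g_{ij}|+r_j\le r'_i$, with equality for some $j$. The same holds with the bases exchanged. In particular, the same cosets of $G$ occur in both.

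The strict inequalities survive rounding when $\eta$ is small. The equalities survive if $q_r=q'_{r'}+r'-r$ whenever $r'-r\in G$. A coupling achieves this with probability close to $1$ if $\Phi$ is sufficiently invariant. The two rounded norms then coincide.

In either case $\int\|m_\omega-tm_{\omega'}\|_1\,d\vartheta$ can be made arbitrarily small. Approximate $m$, in $L^1$ of both marginals, by a locally constant map with finitely supported values. Weak convergence now verifies the hypothesis of Lemma 4.1 for the countable set of lattices. ∎

**Proof of Proposition 4.7.** Along a subsequence, each statement $|f|_{v_i}\le1$, $f\in K$, is eventually true or eventually false. The elements for which it is eventually true form a valuation ring $O$ containing the prime field. So $O$ has finite rank. Let $K=O_0\supsetneq\dots\supsetneq O_r=O$ be its overrings.

Suppose that, after refinement and conjugation, $\Lambda$ lies in $\mathrm{GL}_d(O_j)$ but not in $\mathrm{GL}_d(O_{j+1})$. Let $a$ be an entry of $\mathcal W_1$ that is largest with respect to $O$. Then $a$ is a unit of $O_j$, and $L_1(v_i)=\log|a|_{v_i}>0$ for large $i$. After the restriction of Lemma 4.8, $a^{-M}g$ has entries in $O$ for every path product $g$.

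Reduce to the residue field $\kappa$ of $O_j$. The path products are bounded for the rank one valuation on $\kappa$ defined by $O_{j+1}$. Apply Lemma 4.9 and lift a basis of the invariant lattice to a matrix in $\mathrm{GL}_d(O_j)$. This matrix conjugates the new group into $\mathrm{GL}_d(O_{j+1})$.

Finally we reach $\mathrm{GL}_d(O)$. As the group is finitely generated, it then lies in $\mathrm{GL}_d(O_{v_i})$ for large $i$. ∎

### 4.4 Descent: proof of Proposition 4.4

Suppose otherwise, and choose a degenerate pair of a system and a subfield $K_0$ with $N=\operatorname{trdeg}(K/K_0)$ minimal. Fix $\zeta\in K$ transcendental over $K_0$. By minimality and (D3), every refinement, including the system itself, satisfies
$$(D'_\ell)^{N-1}\cdot D(\zeta)\ge c\,\ell^{N-1}\qquad(\ell\ge1),\tag{4.6}$$
with $c>0$ depending on the refinement.

Let $A=K_0[a_1,\dots,a_r]$ have fraction field $K$, where the $a_i$ include $\zeta$ and the entries of $\mathcal W_1$. Put $H=D(a_1,\dots,a_r)$. Let $\mathcal V$ be the compact metrisable space of multiplicative non-archimedean seminorms on $A$ that are trivial on $K_0$ and have $\max_i\log|a_i|=1$. The formula for $L_\ell$ defines continuous functions $\mathcal V\to[0,1]$.

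**Lemma 4.10.** *There is a probability measure $\beta$ on $\mathcal V$ with*
$$\int\log|f|\,d\beta\ge0\quad(0\ne f\in A),\qquad\int L_\ell\,d\beta\to0.\tag{4.7}$$

**Proof.** On a model carrying $H$ and $D_\ell$, each component $E$ of $H$ defines a point of $\mathcal V$ by $\log|f|=-\operatorname{ord}_Ef/\operatorname{ord}_EH$. Give it the mass
$$\operatorname{ord}_E(H)\,\frac{D_\ell^{N-1}\cdot E}{D_\ell^{N-1}\cdot H}.$$
By the projection formula, the resulting probability $\beta_\ell$ does not depend on the model. It satisfies the first condition, because $D_\ell^{N-1}\cdot\operatorname{div}f=0$ and $f$ has poles only on $H$. By (4.6) and $H\ge D(\zeta)$,
$$\int L_j\,d\beta_\ell=\frac{D_\ell^{N-1}\cdot D_j}{j\,D_\ell^{N-1}\cdot H}\le\frac{\lceil\ell/j\rceil^{N-1}D_j^N}{c\,j\,\ell^{N-1}}.$$
A weak limit $\beta$ has $\int L_j\,d\beta\le D_j^N/(cj^N)\to0$. It inherits the first condition, since $\log|f|$ is upper semicontinuous and bounded above. ∎

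As $A$ is countable, $\beta$-almost every $v$ is an absolute value on $K$ with $L(v)=0$. We discard all other points.

**Lemma 4.11.** *Take a refinement and a $C\in\mathrm{GL}_d(K)$. The restriction of $\beta$ to $U=\{v:C^{-1}\Lambda'C\subset\mathrm{GL}_d(O_v)\}$ is carried by a finite set.*

**Proof.** Let $A'$ be the integral closure in $K$ of the $K_0$-algebra generated by the entries of $C^{-1}\Lambda'C$. By $(\ast)$, it is a finitely generated normal domain with fraction field $K$. Each $v\in U$ has a non-zero centre $\mathfrak p=\{f\in A':|f|_v<1\}$.

If $\mathfrak p$ has height one, it determines $v$ and is a pole of some $a_i$. There are only finitely many such $v$. Since $A'$ has countably many primes, it remains to show that each centre $\mathfrak p$ of height at least two occurs with measure zero.

Choose a Noether normalisation $K_0[y_1,\dots,y_N]\subset A'$ with $y_1,y_2\in\mathfrak p$. Let $X_\ell\subset A$ be the set of entries of $\mathcal W'_\ell$. There is a non-zero $q\in A'$ such that $q\zeta\in A'$ and, for all $\ell$, the set $qX_\ell$ consists of polynomials of degree $O(\ell)$ in fixed generators of $A'$.

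For $0<\eta<1$, let $V$ be the $K_0$-span of the products
$$\zeta^ix_1\cdots x_m,\qquad0\le i\le\eta m\ell,\quad x_j\in X_\ell.$$
By (4.6), and (D2) over $K_0(\zeta)$, we have $\dim V\ge c_1\eta(m\ell)^N$ for large $m$. Here $c_1>0$ is independent of $\ell$ and $\eta$, because $[K:K_0(\zeta,X_\ell)]$ is finite and non-increasing in $\ell$.

With $s=m+\lfloor\eta m\ell\rfloor$, the elements of $q^sV$ lie in $A'$ and have degree $O(m\ell)$. They are thus combinations of fixed module generators of $A'$, with coefficients of degree $O(m\ell)$ in the $y_j$. So the image of $q^sV$ in $A'/(y_1^b,y_2^b)$ has dimension $O(b^2(m\ell)^{N-2})$. For a small constant $c_2>0$ and $b=\lfloor c_2\sqrt\eta\,m\ell\rfloor$, we obtain a non-zero $f\in V$ with $q^sf\in(y_1^b,y_2^b)$.

Suppose the centre $\mathfrak p$ has positive measure. Then for some $\theta>0$ there is a set $U'\subset U$ of positive measure on which $\log|y_1|,\log|y_2|\le-\theta$ and $\log|q|\ge-1/\theta$. On $U'$ we have $\log|f|\le-\theta b+s/\theta$. Everywhere we have $\log|f|\le m\ell(\eta+L'_\ell)$, where $0\le L'_\ell\le L_\ell+O(1/\ell)$. By (4.7),
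$$0\le-\theta b\,\beta(U')+s/\theta+m\ell\Big(\eta+\int L_\ell'\,d\beta\Big).$$
Divide by $m\ell$, let $m\to\infty$, and then let $\ell\to\infty$. This gives $c_2\theta\beta(U')\sqrt\eta\le(1+1/\theta)\eta$, which is false for small $\eta$. ∎

**End of the proof.** The sets $\{v:|f|_v\le1\}$, $f\in K$, generate a countable Boolean algebra that separates points. Call $v$ *typical* if every member of this algebra containing $v$ has positive measure. Almost every point is typical. The sets $U$ of Lemma 4.11 belong to the algebra, so each contains only finitely many typical points. By Proposition 4.7 there can thus be only finitely many typical points $v_1,\dots,v_m$ altogether, and they carry $\beta$.

Apply Proposition 4.7 to each of the $m$ constant sequences in turn. We obtain a refinement whose group is bounded at every $v_i$. Let $A_0\subset A$ be the $K_0$-algebra generated by the coefficients of its characteristic polynomials.

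Every non-zero $f\in A_0$ has $|f|_{v_i}\le1$ for all $i$, and (4.7) forces equality. So $v_1$ is trivial on the fraction field of $A_0$, and by $(\ast)$ it is trivial on $K$. This contradicts $\max_i\log|a_i|_{v_1}=1$. Proposition 4.4 and Theorem 1.1 follow. ∎

### 4.5 Uniform exactness and spectral consequences

**Proof of Corollary 1.2.** Assume b). Let $\mathbf F$ be a free group of finite rank $r$, and let $\mathbf F_0$ be the intersection of its subgroups of index at most $J$. Every $r$-generated finite subgroup in our class is a quotient of the amenable group $\mathbf F/\mathbf F_0^{(d)}$, where $\mathbf F_0^{(d)}$ is the $d$th derived subgroup.

Take $R$ from Theorem 1.1. Pushing forward Følner sets, we find $R'=R'(d,k,J,\varepsilon)$ such that each finite $H\le\langle S\rangle$ carries a probability $m_H$ that is supported in $B_{R'}$ and $\varepsilon$-invariant under $H\cap B_{2R+1}$.

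For each small set $U$ fix an inclusion $U\subset gHB_R$, and write $x=gh_xb_x$ for $x\in U$. Neighbours $x,y\in U$ have $h_x^{-1}h_y\in H\cap B_{2R+1}$. Let $\xi_x$ be the expectation of $gh_xm_H$, where $U$ is the random piece containing $x$. Then (1.1) holds with radius $R+R'$ and error $3\varepsilon$.

Assume a). For finite $\langle S\rangle$, the average of the $x^{-1}\xi_x$ is an $\varepsilon$-invariant probability on $B_R$. So any ultraproduct of finite subgroups from the class is uniformly amenable, and therefore satisfies a non-trivial law [9]. It is linear over the ultraproduct of the fields $\overline K$, so a subgroup of finite index fixes a complete flag. By Łoś's theorem the same holds, with bounded index, for almost all factors. This rules out a sequence violating b). ∎

Now let $Y$ be a Hilbert space, and consider the band operator
$$(Af)(x)=\sum_{s\in S\cup\{1\}}b_s(x)f(xs)$$
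on $\ell^2(\langle S\rangle,Y)$, with bounded operator-valued coefficients. Write $\nu_U(A)$ for the infimum of $\|Af\|$ over unit vectors supported in $U$, and $\nu(A)$ when $U$ is the whole group. The pseudospectrum $\operatorname{spec}_\eta A$ consists of the $\lambda$ for which $\nu(A-\lambda)$ or $\nu((A-\lambda)^*)$ is less than $\eta$. Define $\gamma_\eta(A)$ in the same way with $\inf_U\nu_U$ in place of $\nu$, where $U$ runs through the translates of windows of radius $R$.

**Corollary 4.12 (Inclusions for the pseudospectrum).** *Let $K$ be any field, let $S$ and $R$ be as in Theorem 1.1, and put $\delta=\sqrt{2\varepsilon}\sum_{s\in S}\|b_s\|_\infty$. Then*
$$\gamma_\eta(A)\subset\operatorname{spec}_\eta A\subset\gamma_{\eta+\delta}(A)\qquad(\eta>0).$$

**Proof.** We use the commutator argument of [6]. For small $U$, let $\omega_U$ be $1_U$ times the square root of the probability that $U$ is a piece. Then $\sum_U\omega_U^2=1$ and $\sum_U|\omega_U(x)-\omega_U(xs)|^2\le2\varepsilon$. Minkowski's inequality gives
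$$\Big(\sum_U\|A\omega_Uf\|^2\Big)^{1/2}\le\|Af\|+\delta\|f\|,\qquad\text{while}\quad\sum_U\|\omega_Uf\|^2=\|f\|^2.$$
Hence $\nu(A)\le\inf_U\nu_U(A)\le\nu(A)+\delta$. Apply this to $A-\lambda$ and its adjoint. ∎

**Corollary 4.13 (Spectral radii).** *Fix $d,k,J$ and consider the $k$-marked subgroups of $\mathrm{GL}_d$, over all fields, that satisfy b). If a sequence of them converges as marked groups, then the norms of all group ring elements in the regular representations converge to those of the limit. The spectral radii of their simple random walks contain no infinite strictly increasing sequence.*

**Proof.** Ozawa [15] shows that a common modulus of uniform exactness implies the first statement. For the second, the construction in Section 4.1 gives a subsequence $\Gamma_n$ that converges to a group $\Gamma$ and consists of quotients of $\Gamma$. The spectral radii of the $\Gamma_n$ are thus at least that of $\Gamma$, and they converge to it. ∎

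## 5 Examples

**Torsion-free groups.** Condition b) holds with $J=1$. So torsion-free subgroups of $\mathrm{GL}_d$, over all fields at once, are uniformly exact with a modulus depending only on $d$.

**General linear groups.** For $d\ge2$, the abstract group $\mathrm{GL}_d(K)$ is uniformly exact if and only if $K$ contains no infinite algebraic extension of a finite field.

If $K$ contains such an extension, the subgroups $\mathrm{SL}_2(\mathbb F_q)$ violate b). In characteristic zero, b) is Jordan's theorem. If $K\cap\overline{\mathbb F}_p$ is finite, then elements of finite order have only finitely many possible eigenvalues. Burnside's trace argument bounds the order of the semisimplification of a finite subgroup, and the kernel is unipotent.

**Infinite constant fields.** The criterion depends on the group and not just on the field. The group $\mathrm{SL}_d(\overline{\mathbb F}_p[t])$, $d\ge2$, is not uniformly exact. Its congruence subgroup modulo $t$ is uniformly exact, because all its finite subgroups are unipotent.

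## 6 Directions of extension

**Effective radii.** Our proof uses compactness several times and gives no explicit bound on $R(d,k,\varepsilon)$. We do not know whether $R$ can be taken polynomial in $1/\varepsilon$.

**Large finite subgroups.** Without b), Corollary 4.12 reduces spectral questions to patches on bounded thickenings of finite linear groups. We do not know whether the chain condition of Corollary 4.13 persists in this generality.
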